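# Sharp growth asymptotics and generic directions in acylindrically hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an acylindrically hyperbolic group with an arbitrary finite generating set. We prove that the sphere of radius $n$ has $c_n\lambda^n+O(\lambda_0^n)$ elements, where $c_n\ge1$ is periodic and $\lambda_0<\lambda$. In particular, mapping class groups and $\mathrm{Out}(F_r)$ have purely exponential growth. We show that Patterson–Sullivan almost every direction in the Cayley graph is logarithmically Morse, and that a normal subgroup has full growth rate exactly when the quotient is amenable. No strongly contracting element is assumed. We also disprove Sullivan's conjecture on sublinear excursions for groups of divergence type.

## 1. Introduction

Throughout, $G$ is a finitely generated acylindrically hyperbolic group and $S$ is any finite symmetric generating set. Write $|g|$ and $d$ for the word length and word metric, and $S_n$ and $B_n$ for spheres and balls. Put $s_n=\#S_n$ and $\lambda=\lim s_n^{1/n}>1$. Since $s_{n+k}\le s_ns_k$, we have $s_n\ge\lambda^n$.

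Qing and Yang [QY], extending [GQR], proved that sublinearly Morse directions have full Patterson–Sullivan measure for statistically convex-cocompact actions with a strongly contracting element. The sublinearly Morse boundary is a quasi-isometry invariant [QRT], but strong contraction is not. Pseudo-Anosov axes can fail to be strongly contracting in a Cayley graph [RV], and it is unknown in general whether Cayley graphs of mapping class groups have any strongly contracting element. Without one, even the order of magnitude of $s_n$ was unknown.

### Growth

Coornaert [Co] proved *purely exponential growth*, $s_n\asymp\lambda^n$, for hyperbolic groups. Yang [Ya] proved it in the presence of a strongly contracting element. Choi [Ch1, Question 1.7] asked whether it holds for mapping class groups or $\mathrm{Out}(F_r)$, even for one generating set. The best previous bounds are due to Ding and Yang [DY1]: $s_n\le\lambda^ne^{o(n)}$ in general, and $s_n\le n^{O(1)}\lambda^n$ for mapping class groups.

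**Theorem A.** *The growth series $\sum s_nz^n$ extends meromorphically to a disc of radius greater than $1/\lambda$. There are $\lambda_0<\lambda$ and a periodic sequence $c_n\ge1$ such that*
$$s_n=c_n\lambda^n+O(\lambda_0^n).$$

Periodicity is necessary. For $\mathbb Z/2*\mathbb Z/3$ with its standard generators, $s_{2k}=2\cdot2^k$ and $s_{2k+1}=3\cdot 2^k$ when $k\geq1$. For hyperbolic groups, Theorem A follows from Cannon's automaton [Ca] and [Co]. To my knowledge, the asymptotic formula is new even for relatively hyperbolic groups with arbitrary generators.

Ding and Yang [DY2, Theorem D] proved that the number of conjugacy classes meeting $B_n$ is $\asymp\#B_n/n$. They noted that purely exponential growth would then settle a conjecture of Antolín and Ciobanu [AC], which is the last assertion below.

**Corollary.** *The number of conjugacy classes meeting $B_n$ is $\asymp\lambda^n/n$, and the conjugacy growth series is transcendental.*

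Indeed, that series is $\asymp-\log(1-\lambda t)$ as $t\uparrow1/\lambda$, which is impossible for an algebraic function. This corollary is the only result here whose proof relies on a preprint.

### Generic directions

Compactify $G$ using the functions $y\mapsto d(y,x)-|x|$ and pointwise convergence. A *Patterson–Sullivan measure* is a weak limit, along a sequence $t\uparrow1/\lambda$, of the probability measures proportional to $\sum_gt^{|g|}\delta_g$. It is carried by the horofunction boundary.

Put $\kappa(t)=\log(e+t)$. A geodesic ray $\gamma$ from $1$ is *log-Morse* if for all $q,Q$ there is $\chi$ such that every $(q,Q)$-quasi-geodesic with endpoints on $\gamma$ lies in $\{x:d(x,\gamma)\le\chi\,\kappa(|x|)\}$.

**Theorem B.** *For every Patterson–Sullivan measure of $(G,S)$, almost every horofunction differs by a bounded function from the Busemann function of a log-Morse geodesic ray.*

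For Cayley graphs, this removes the contraction hypothesis of [QY] and replaces an unspecified sublinear function by the logarithm.

### Normal subgroups

**Theorem C.** *A normal subgroup $H\lhd G$ satisfies $\limsup\#(H\cap B_n)^{1/n}=\lambda$ if and only if $G/H$ is amenable.*

This criterion is due to Grigorchuk and Cohen for free groups. It was proved for hyperbolic groups in [CDS], and for strongly positively recurrent actions on hyperbolic spaces in [CDST]. The present case is posed as open in [DY1]. For example, the Torelli group is exponentially negligible in every Cayley graph of the mapping class group of a closed surface of genus at least two.

### Sullivan's conjecture

Qing and Yang also propose weakening statistical convex-cocompactness to divergence type, through a strengthening of a conjecture of Sullivan [Su, after Corollary 19]. For a discrete group $\Gamma<\mathrm{Isom}(\mathbb H^n)$ of divergence type, the conjecture says that $d(\gamma(t),\Gamma o)/t\to0$ for Patterson–Sullivan almost every ray $\gamma$. Sullivan proved this when the Bowen–Margulis measure is finite. The general case is listed as open in [QY] and [Ch2].

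**Theorem D.** *For every $n\geq2$ there is a non-elementary discrete group $\Gamma<\mathrm{Isom}(\mathbb H^n)$ of divergence type such that $\limsup d(\gamma(t),\Gamma o)/t=1$ for Patterson–Sullivan almost every ray.*

The proof, in §8, is independent of the rest of the paper.

### Method

There are two main ideas. First, we weight elements by word length but group them by their displacement in an auxiliary quasi-tree. Concatenation then has bounded multiplicity, which gives purely exponential growth. Second, we cut typical geodesics at points near which every competing geodesic must pass. This encodes normal forms by a graph with finitely many vertices and countably many edges, in which long edges are exponentially rare.

Lemma 4 is a version of Yang's extension lemma [Ya]. The cuts are modelled on the cone points of Ornstein–Zernike theory [CIV], and Lemma 12 adapts Cannon's argument [Ca].

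## 2. The auxiliary quasi-tree

By Balasubramanya [Ba], $G$ has a generating set $X$ whose Cayley graph is quasi-isometric to a tree, and on which $G$ acts acylindrically and non-elementarily. Adding finitely many generators preserves these properties, so assume $S\subset X$. Let $\rho$ be the word metric of $X$, and call $\|g\|=\rho(1,g)$ the *norm* of $g$. Thus $\rho\le d$. Gromov products always refer to $\rho$:
$$(x|y)_o=\tfrac12\big(\rho(o,x)+\rho(o,y)-\rho(x,y)\big).$$

Acylindricity means that for each $r$ there are $\ell,N$ such that, if $\rho(x,y)\ge\ell$, at most $N$ elements move both $x$ and $y$ by at most $r$. Every subgroup has bounded orbits, is virtually cyclic, or contains infinitely many independent loxodromic elements [Os, Theorem 1.1]. In the last case it is called *non-elementary*. Infinite normal subgroups are non-elementary [Os, Lemma 7.1].

The next lemma is standard; compare [Ke].

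**Lemma 1.** *There are a simplicial tree $T$, a map $\phi$ from $G$ to its vertices, and $\delta\ge1$ such that*
$$\rho(x,y)-\delta\le d_T(\phi x,\phi y)\le\rho(x,y),\tag{1}$$
*and, for every finite sequence $x_0,\dots,x_k$ and every $o$,*
$$(x_0|x_k)_o\ge\min_i\,(x_i|x_{i+1})_o-\delta.\tag{2}$$

*Proof.* Identify $x$ and $y$ if they have the same norm $r$ and are joined by an $X$-path in $\{\|\cdot\|\ge r\}$. In a quasi-tree, every path from $x$ to $y$ passes uniformly close to every point of a geodesic $[x,y]$ (the bottleneck property [Ma]). So $[x,y]$ stays at norm at least $r-O(1)$, and hyperbolicity gives $\rho(x,y)\le\delta_0$ for a uniform $\delta_0\geq1$.

A class of norm $r\geq1$ is adjacent to exactly one class of norm $r-1$, and to no other class of norm $r$. Hence the quotient graph $T$ is a tree. A geodesic in $T$ descends toward $\phi(1)$ and then ascends, and both parts lift to geodesics toward $1$. This proves (1) with $\delta_0$. In a tree, (2) holds without error, so $\delta=2\delta_0$ works for both statements. ∎

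**Lemma 2.** *For each $r$ there is an integer $\ell(r)\geq1$, and for each $K$ there is $R(r,K)$, such that*
$$\rho(x,y),\rho(x',y')\le r,\qquad\rho(x,x')\ge\ell(r),\qquad d(x,x'),d(y,y')\le K$$
*together imply $d(x,y)\le R(r,K)$.*

*Proof.* Assume $x=1$. There are finitely many possibilities for the pair $(x',y^{-1}y')$. If $y_1$ and $y_2$ occur for the same pair, then $y_2y_1^{-1}$ moves both $1$ and $x'$ by at most $2r$. Acylindricity leaves finitely many possibilities for $y$. ∎

Call $g$ a *$(c,f)$-marker of $k$* if $(1|gf)_g$, $(1|k)_g$ and $(1|k)_{gf}$ are all at most $c$.

**Lemma 3.** *If $\|f\|\ge\ell(4c+2\delta)$, then the number of $(c,f)$-markers of $k$ of norm $N$ is bounded independently of $k$ and $N$.*

*Proof.* Let $g,g'$ be two such markers. Since $(g|k)_1,(g'|k)_1\ge N-c$, inequality (2) gives $\rho(g,g')\le2c+2\delta$. The norms of $gf$ and $g'f$ differ by at most $2c$, so similarly $\rho(gf,g'f)\le4c+2\delta$. Lemma 2 now bounds $d(g,g')$. ∎

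**Lemma 4.** *Let $H\le G$ be non-elementary. There are an integer $K$, a finite set $F\subset H$, and an operation $g*h=gfh$ on $G$, with $f=f(g,h)\in F$, such that:*

1. *$(1|g*h)_g\le K$, $\ \big|\|g*h\|-\|g\|-\|h\|\big|\le K$, and $|g*h|\le|g|+|h|+K$;*
2. *for all $k$ and $N$, at most $K$ pairs $(g,h)$ satisfy $g*h=k$ and $\|g\|=N$.*

*Proof.* Take independent loxodromics $a_1,a_2,a_3\in H$. Choose $c_0$ bounding $(a_i^n|a_j^n)_1$ for all $i\ne j$ and $n\in\mathbb Z$, and put $c=c_0+2\delta$. Let $F=\{a_1^n,a_2^n,a_3^n\}$, with $n$ so large that all three norms exceed $2c$ and $\ell(4c+2\delta)$.

By (2), at most one $f\in F$ has $(g^{-1}|f)_1>c-\delta$, and at most one has $(f^{-1}|h)_1>c-\delta$. Choose $f$ satisfying neither inequality, and put $k=gfh$. Then
$$(1|gf)_g\le c-\delta,\qquad(k|gf)_g=\|f\|-(g|k)_{gf}>c.$$
So (2) gives $(1|k)_g\le c$. Symmetrically, $(1|k)_{gf}\le c$. Thus $g$ is a $(c,f)$-marker of $k$. The first assertion follows, and Lemma 3 gives the second. ∎

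## 3. Purely exponential growth

**Proposition 5.** *There is $C_0\geq1$ such that, for all $N$ and $n$,*
$$\sum_{\|g\|=N}\lambda^{-|g|}\le C_0\qquad\text{and}\qquad s_n\le C_0^2\lambda^n.$$

*Proof.* For $1/(2\lambda)<t<1/\lambda$, put $Z_N=\sum_{\|g\|=N}t^{|g|}$ and $Z=\sup_NZ_N$. Then $Z<\infty$, because $\sum_gt^{|g|}$ converges. Lemma 4 gives
$$Z_N^2\le t^{-K}\sum_{\|g\|=\|h\|=N}t^{|g*h|}\le Kt^{-K}\sum_{|j|\le K}Z_{2N+j}\le C_0Z,$$
where $C_0=K(2K+1)(2\lambda)^K$. Hence $Z\le C_0$. Letting $t\uparrow1/\lambda$ proves the first inequality.

Put $a_k=s_k\lambda^{-k}$. Since $\|g\|\le|g|$, we get $\sum_{k=0}^na_k\le C_0(n+1)$. By submultiplicativity,
$$\sqrt{a_n}\le\sqrt{a_ka_{n-k}}\le\tfrac12(a_k+a_{n-k}).$$
Averaging over $0\le k\le n$ gives $\sqrt{a_n}\le C_0$. ∎

## 4. Linear progress

Proposition 7 below, and a projection-complex form of Lemma 6, are due to Ding and Yang [DY2]. We give short proofs in our setting.

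From now on, paths and geodesics lie in $\mathrm{Cay}(G,S)$ unless stated otherwise. By (1), the image under $\phi$ of a path of length $n$ visits every vertex $v_0,\dots,v_p$ of the $T$-geodesic between its endpoints. The first-visit times $t_0<\dots<t_p$ satisfy
$$\sum_a(t_{a+\ell}-t_a)\le\ell n,\qquad\text{where }\ell:=\ell(\delta).\tag{3}$$

A *$K$-crossing* of a segment of length $\ell$ in $T$ is a path of length at most $K$ whose endpoints map to the two ends of the segment, in either order. By Lemma 2, there is an integer $R_K$ such that
$$\text{the union of two $K$-crossings of one segment has $d$-diameter at most }R_K.\tag{4}$$

**Lemma 6.** *For each $\eta>0$ there is $M$ such that every geodesic $w_0,\dots,w_n$ and every subdivision $0=n_0<\dots<n_k=n$ satisfy*
$$\sum_{j=1}^k\rho(w_{n_{j-1}},w_{n_j})\le\rho(w_0,w_n)+\eta n+Mk.$$

*Proof.* Put $K=2\ell/\eta$ and root $T$ at $\phi w_0$. Let $\sigma_j=[\phi w_{n_{j-1}},\phi w_{n_j}]$. For a vertex $v$ of depth at least $\ell$, let $e(v)$ be the segment of length $\ell$ from $v$ toward the root. An *incidence* is a pair $(v,j)$ with $e(v)\subset\sigma_j$. Each $\sigma_j$ consists of at most two monotone segments, so it contributes at least $\rho(w_{n_{j-1}},w_{n_j})-\delta-2\ell$ incidences.

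Call $(v,j)$ *fast* if the $j$-th block of $w$ contains a $K$-crossing of $e(v)$ that starts more than $R_K$ steps from both ends of the block. By (3), the number of incidences that are not fast is at most
$$W=\ell n/K+(2R_K+2)k.$$
Since $w$ is geodesic, (4) shows that each $v$ has at most one fast incidence. Hence vertices with more than one incidence account for at most $2W$ incidences.

It remains to count vertices with exactly one incidence. The points $\phi w_{n_j}$ and the branch points cut the tree $\bigcup\sigma_j$ into at most $2k$ monotone arcs. At most $2k\ell$ vertices $v$ of this tree have $e(v)$ not contained in one arc. Suppose that $e(v)$ lies in one arc and in exactly one $\sigma_j$. Then the concatenation $\sigma_1\cdots\sigma_k$ crosses each edge of $e(v)$ exactly once, so $e(v)\subset[\phi w_0,\phi w_n]$. There are at most $\rho(w_0,w_n)$ such vertices.

Thus there are at most $2W+2k\ell+\rho(w_0,w_n)$ incidences, and the lemma follows. ∎

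**Proposition 7.** *There are $\varepsilon,\theta\in(0,1)$ and $C$ such that, for all $n$,*
$$\#\{g\in S_n:\|g\|<\varepsilon n\}\le C\theta^n\lambda^n.$$

*Proof.* Choose $\alpha>0$ with $2C_0^2\sqrt{3\alpha C_0}\le1/2$. Let $M$ be given by Lemma 6 for $\eta=\alpha/8$. Fix an integer $b_0\ge\max(1,8M)/\alpha$. By Proposition 5,
$$\sum_{b_0<b\le2b_0}\lambda^{-b}\,\#\{g\in S_b:\|g\|\le\alpha b\}\le C_0(2\alpha b_0+1)\le3\alpha C_0b_0.$$
So there is $b>b_0$ for which at most $3\alpha C_0\lambda^b$ elements of $S_b$ have norm at most $\alpha b$.

Let $g\in S_n$ satisfy $\|g\|<\alpha n/8$. Divide a geodesic for $g$ into $k=\lfloor n/b\rfloor$ blocks of length $b$ and a remainder. By Lemma 6, the norms of the blocks sum to at most $\|g\|+b+\alpha kb/4$. For large $n$ this is at most $\alpha kb/2$, so at least half of the blocks have norm at most $\alpha b$. The number of such $g$ is therefore at most
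$$2^k(3\alpha C_0)^{k/2}C_0^{2k+2}\lambda^n\le C_0^2\,2^{-k}\lambda^n.$$
Take $\varepsilon=\alpha/8$ and $\theta=2^{-1/b}$. ∎

Fix these $\varepsilon$ and $\theta$, and take $C\ge C_0^2$. An interval $[j,k]$ is *slow* for a path $w$ if $\rho(w_j,w_k)<\varepsilon(k-j)$.

**Lemma 8.** *Given $\varepsilon'>0$ and $q\ge1$ there is $R$, and given also $Q$ there is $L\geq1$, with the following property. Let $w$ be a path of length $n\ge L$ with $\rho(w_0,w_n)\ge\varepsilon'n$. Let $\beta$ be a path from $x$ to $y$ of length at most $q\,d(x,y)+Q$, where $d(x,w_0),d(y,w_n)\le R$. Then some vertex of $\beta$ is within $d$-distance $R$ of $w$ and at $d$-distance at least $\varepsilon'n/5$ from both $x$ and $y$.*

*Proof.* Put $K=15q\ell/\varepsilon'$ and $R=R_K$, and let $n$ be large. Add geodesics of length at most $R$ to $\beta$ to obtain a path $\beta'$ from $w_0$ to $w_n$ of length at most $2qn$.

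The geodesic $v_0,\dots,v_p$ from $\phi w_0$ to $\phi w_n$ has $p\ge\varepsilon'n-\delta$. So there are at least $\varepsilon'n/5$ integers $a\in[p/4,p/2]$, all with $a+\ell\le p$. The sums (3) for $w$ and $\beta'$ total at most $3q\ell n$. Hence, for one such $a$, both paths contain a $K$-crossing from $v_a$ to $v_{a+\ell}$.

By (4), the initial vertex of the crossing in $\beta'$ is within $R$ of $w$. Its distance from $w_0$ and from $w_n$ is at least $p/4>R+\varepsilon'n/5$. It therefore lies on $\beta$ and has the required properties. ∎

## 5. Proof of Theorem B

Order $S$, and order words first by length and then lexicographically. The *normal form* $\mathrm{nf}(g)$ is the least word representing $g$. Let $\mathcal L$ be the set of normal forms. These words are geodesic, and subwords of normal forms are normal forms. We view a word $w$ as a path $w_0=1,w_1,\dots$.

As usual, it suffices to consider $(q,Q)$-quasi-geodesics that are paths in which each subpath, from $x$ to $y$ say, has length at most $q\,d(x,y)+Q$.

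Call a finite or infinite geodesic from $1$ *$A$-good* if it has no slow interval $[j,k]$ with $k-j\ge A\kappa(k)$.

**Lemma 9.** *Let $R=R(\varepsilon,q)$ be as in Lemma 8. There is $\chi=\chi(A,q,Q)$ with the following property. If $w$ is $A$-good and $\beta$ is a $(q,Q)$-quasi-geodesic with endpoints on $w$, then each vertex $x$ of $\beta$ lies in a subpath of length at most $\chi\kappa(|x|)$ whose endpoints are within $R$ of $w$. In particular, $A$-good rays are log-Morse.*

*Proof.* Take a minimal subpath containing $x$ with endpoints within $R$ of $w$, say of $w_j$ and $w_k$, where $j\le k$. None of its interior vertices is within $R$ of $w$. Lemma 8 forces $k-j<\max(L,A\kappa(k))$, so the subpath has length $O(\kappa(k))$. It follows that $|x|\ge k-O(\kappa(k))$, and hence $\kappa(k)=O(\kappa(|x|))$. ∎

An $A$-good ray also satisfies the other formulation of the Morse property in [QRT]. That formulation concerns initial portions of quasi-geodesics from $1$ that come within $o(k)$ of a distant point $w_k$. Join such a path to $w_k$ and apply Lemma 8 with $q+1$ in place of $q$. The original path then comes uniformly close to $w$ at distance at least $\varepsilon k/5$ from $1$, and Lemma 9 controls everything before that point.

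Let $G_A$ be the set of elements with $A$-good normal form. By Propositions 5 and 7,
$$\frac{\#(S_n\setminus G_A)}{s_n}\le C^3\sum_{k\ge0}\ \sum_{l\ge A\kappa(k)}\theta^l.$$
The right side is independent of $n$ and tends to $0$ as $A\to\infty$. A Patterson–Sullivan measure $\nu$ is a weak limit of convex combinations of uniform measures on spheres. Therefore the closures of the sets $G_A$ satisfy $\nu(\overline{G_A})\to1$.

It thus suffices to consider a boundary point $\xi=\lim x_n$ with $x_n\in G_A$. After passing to a subsequence, the paths $\mathrm{nf}(x_n)$ converge to an $A$-good ray $\gamma$, which is log-Morse. Its Busemann function is $b_\gamma(y)=\inf_i(d(y,\gamma_i)-i)$. The triangle inequality gives $\xi\le b_\gamma$.

Fix $y\in G$. The path $[1,y]\cup[y,x_n]$ is a $(1,2|y|)$-quasi-geodesic. Apply Lemma 9 at its vertex $y$. It shows that $[y,x_n]$ passes within $R=R(\varepsilon,1)$ of a vertex of $\mathrm{nf}(x_n)$ whose index $i$ is bounded independently of $n$. For large $n$ this vertex is $\gamma_i$, so
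$$d(y,x_n)-|x_n|\ge d(y,\gamma_i)-i-2R\ge b_\gamma(y)-2R.$$
Since $R$ does not depend on $y$, we obtain $b_\gamma-2R\le\xi\le b_\gamma$. ∎

## 6. Proof of Theorem A

### Cuts

Let $m$ be a large integer, to be fixed in Lemma 11, and put $D=\varepsilon m/4$. Assume $D\ge4\delta$ and $\varepsilon D>\delta$.

Let $w$ be any word of length $n$, not necessarily geodesic. A *cut* of $w$ is a multiple $i$ of $m$, with $m\le i\le n-m$, such that

- **(C1)** $(w_{i-m}|w_{i+m})_{w_i}\le D-\delta$;
- **(C2)** $\rho(w_i,w_k)\ge\frac\varepsilon2|k-i|+2D$ whenever $0\le k\le n$ and $|k-i|\ge m$.

In the next lemma, a subword $w[a,b]$ keeps the numbering of $w$.

**Lemma 10.** *There is $R_1$ such that the following hold whenever $i$ is a cut of $w$.*

1. *If $j\le i-m$ and $k\ge i+m$, then $(w_j|w_k)_{w_i}\le D$ and $\rho(w_j,w_k)\ge\frac\varepsilon2(k-j)+2D$.*
2. *A position $i'\le i$ is a cut of $w$ if and only if it is a cut of $w[0,i+m]$. A position $i'\ge i$ is a cut of $w$ if and only if it is a cut of $w[i-m,n]$.*
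3. *Every geodesic from $w_0$ to $w_n$ passes within $d$-distance $R_1$ of $w_i$.*

*Proof.* For part 1, apply (2), based at $w_i$, to the sequence
$$w_{i-m},w_{i-m-1},\dots,w_j,\ w_k,w_{k-1},\dots,w_{i+m}.$$
By (C2), every consecutive pair other than $(w_j,w_k)$ has Gromov product at least $2D-\frac12>D$. So (C1) forces $(w_j|w_k)_{w_i}\le D$. The distance bound now follows from (C2).

For part 2, restriction preserves cuts. Conversely, suppose that $i'<i$ is a cut of $w[0,i+m]$. Then $i'\le i-m$, and the missing instances of (C2) are supplied by part 1 with $j=i'$. The other side is symmetric.

For part 3, take $R,L$ from Lemma 8 for $(\varepsilon',q,Q)=(\varepsilon/2,1,0)$. Let $x$ be the last vertex of the geodesic within $R$ of some $w_j$ with $j\le i$. Let $y$ be the first vertex from $x$ onward within $R$ of some $w_k$ with $k\ge i$. No vertex strictly between $x$ and $y$ is within $R$ of $w$. By part 1 and Lemma 8, either $j>i-m$, or $k<i+m$, or $k-j<L$. So $R_1=R+m+L$ works. ∎

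**Lemma 11.** *If $m$ is large enough, there is $\lambda_1<\lambda$ such that only $O(\lambda_1^n)$ normal forms of length $n$ have at most two cuts.*

*Proof.* Let $i\in[m,n-m]$ be a multiple of $m$ that is not a cut. We first show that $i$ lies in a slow interval of length at least $D$.

If (C2) fails at $k$, the interval between $i$ and $k$ is slow, since $2D=\varepsilon m/2$. If (C1) fails, the median of $\phi w_{i-m},\phi w_i,\phi w_{i+m}$ is at distance at least $D-2\delta\ge D/2$ from $\phi w_i$. This median is visited at times $j\le i\le k$. Then $k-j\ge D$ and $\rho(w_j,w_k)\le\delta<\varepsilon D$, so $[j,k]$ is slow.

If $w$ has at most two cuts, these intervals cover at least $n/m-4$ multiples of $m$. Choosing greedily by length gives a disjoint subfamily whose concentric triples cover the same points. The triple of an interval of length $l\ge D$ contains at most $3l/m+1\le7l/(\varepsilon m)$ multiples of $m$. So the subfamily has total length at least $\varepsilon(n-4m)/7$, and it has at most $n/D$ members.

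Such a family is determined by its endpoints. Hence there are $O(e^{h(2/D)n})$ possible families, where $h(x)=-x\log x-(1-x)\log(1-x)$. By Propositions 5 and 7, each family is realized by at most
$$C^{2n/D+1}\,\theta^{\varepsilon(n-4m)/7}\,\lambda^n$$
normal forms. Fix $m$ so large that $e^{h(2/D)}C^{2/D}\theta^{\varepsilon/7}<1$. ∎

### Finitely many states

A *head* is a word $x\in\mathcal L$ for which $|x|-m$ is a cut. Let $\tau(x)$ be its last $2m$ letters, and put
$$\mathrm{Fol}(x)=\{y:\ xy\in\mathcal L\text{ and }|x|-m\text{ is a cut of }xy\}.$$
The *state* of $x$ is the pair $(\tau(x),\mathrm{Fol}(x))$.

**Lemma 12.** *There are finitely many states.*

*Proof.* For a head $x$, the position $|x|-m$ is a cut of $xy$ exactly when $m$ is a cut of $\tau(x)y$. Suppose this holds, and put $R_2=R_1+m$. By Lemma 10(3),
$$\mathrm{nf}(xy)=\mathrm{nf}(xb)\,\mathrm{nf}(b^{-1}y)\quad\text{for some }b\in B_{R_2}.$$
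Therefore $xy\in\mathcal L$ if and only if $xy$ precedes or equals $\mathrm{nf}(xb)\,\mathrm{nf}(b^{-1}y)$ for every $b\in B_{R_2}$.

For each such $b$, record the difference between the lengths of $x$ and $\mathrm{nf}(xb)$. It lies in $[-R_2,R_2]$. If one of these two words is a prefix of the other, record the leftover word. Otherwise, record which is lexicographically first.

These records determine the comparisons for every $y$. Together with $\tau(x)$, they determine $\mathrm{Fol}(x)$, and they take finitely many values. ∎

Let $x$ be a head and $y\in\mathrm{Fol}(x)$. Call $y$ *terminal* if $xy$ has no cut after $|x|-m$. Call $y$ a *step* if there is exactly one later cut and it equals $|xy|-m$. By Lemma 10(2), these conditions depend only on $\tau(x)y$.

If $y$ is a step, then $xy$ is a head, and Lemma 10(2) gives
$$\mathrm{Fol}(xy)=\{y':\ yy'\in\mathrm{Fol}(x)\text{ and }|xy|-m\text{ is a cut of }xyy'\}.$$
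When $yy'\in\mathrm{Fol}(x)$, the last condition can be read from $\tau(x)yy'$. So the state of $xy$ depends only on $y$ and the state of $x$. We obtain a directed graph whose vertices are the states and whose edges are labelled by steps.

Split a normal form $m$ letters after each of its cuts. By Lemma 10(2), this gives a bijection between normal forms having a cut and factorizations
$$x\,y_1\cdots y_k\,y'\qquad(k\ge0),\tag{5}$$
where $x$ is a head with exactly one cut, $y_1,\dots,y_k$ is an edge path starting at the state of $x$, and $y'$ is terminal at the last state.

### The growth series

Give a word of length $n$ the weight $z^n$. Define generating functions as follows:

- $f_0(z)$ counts normal forms without cuts;
- the row vector $\mathbf a(z)$ counts heads with exactly one cut, by state;
- the square matrix $\mathbf M(z)$ counts steps between states;
- the column vector $\mathbf b(z)$ counts terminal words, by state.

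For a step or terminal word $y$, the word $\tau(x)y$ is a normal form with at most two cuts. By Lemma 11, all these series are holomorphic in $|z|<1/\lambda_1$. Also $\mathbf M(0)=0$. By (5),
$$f(z):=\sum_ns_nz^n=f_0(z)+\mathbf a(z)\,(I-\mathbf M(z))^{-1}\,\mathbf b(z).\tag{6}$$
The matrix is finite, so (6) is a meromorphic continuation to $|z|<1/\lambda_1$.

Proposition 5 gives $|f(z)|\le C_0^2/(1-\lambda|z|)$ for $|z|<1/\lambda$. Hence the poles on $|z|=1/\lambda$ are simple. It remains to locate them.

For $0<t<1/\lambda$, the vector $\Phi$ with entries $\sum_{y\in\mathrm{Fol}(x)}t^{|y|}$ is finite and positive, and $\mathbf M(t)\Phi\le\Phi$. So $\mathbf M(t)$ has spectral radius at most $1$, and by continuity so does $\mathbf M(1/\lambda)$.

Order the strongly connected components of the graph so that $\mathbf M$ is block triangular. Call a component *maximal* if its block in $\mathbf M(1/\lambda)$ has spectral radius $1$. If $(r_\sigma)$ is a positive Perron eigenvector of such a block, then
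$$p(y)=\lambda^{-|y|}r_{\sigma'}/r_\sigma,\qquad y:\sigma\to\sigma',\tag{7}$$
defines transition probabilities on the edges of the component.

Suppose that $\zeta/\lambda$ is a pole, with $|\zeta|=1$. Some diagonal block of $\mathbf M(\zeta/\lambda)$ has eigenvalue $1$, and its component must be maximal. Rescaling an eigenvector gives $v\ne0$ with
$$v_\sigma=\sum_{y:\sigma\to\sigma'}p(y)\,\zeta^{|y|}v_{\sigma'}.$$
At a state maximizing $|v_\sigma|$, this forces $v_\sigma=\zeta^{|y|}v_{\sigma'}$ for every outgoing edge in the component. The equality then propagates through the component. Following a cycle shows that $\zeta$ is a root of unity.

Subtracting the finitely many principal parts on $|z|=1/\lambda$ leaves a function holomorphic in a larger disc. Therefore $s_n=c_n\lambda^n+O(\lambda_0^n)$, with $c_n$ periodic and $\lambda_0<\lambda$. Since $s_n\ge\lambda^n$, each $c_n$ is real and at least $1$. ∎

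## 7. Proof of Theorem C

**Lemma 13.** *Let $\sigma$ be a state in a maximal component. The labels of closed edge paths at $\sigma$ generate a subgroup $\Gamma$ of finite index in $G$.*

*Proof.* We show that infinite index would produce more elements than Proposition 5 allows.

*Step 1: typical loops.* Run the chain (7) from $\sigma$. Let $u_j$ be the element read up to the $j$-th return, with $u_0=1$. The increments are independent and identically distributed. They have finite mean length, since the component is finite and step lengths have exponential tails. By (5), different closed paths represent different elements. By (7), the label $u$ of a closed path occurs among the $u_j$ with probability $\lambda^{-|u|}$.

Each return lies $m$ letters after a cut. So $\|u_j\|\to\infty$ by (C2), and Lemma 10(1) gives
$$(1|u_j)_{u_i}\le D+3m\qquad(i\le j).\tag{8}$$
There are at least two first-return loops, since each has probability less than $1$. Hence $\Gamma$ contains a free semigroup of rank two. It has unbounded orbits, so it is non-elementary. We use Lemma 4 with $F\subset\Gamma$.

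Put $c=D+3m+\delta$. Fix the label $a$ of a closed path, with $j_0$ returns say, such that $\|a\|\ge\ell(4c+2\delta)$. The strong law of large numbers gives $\alpha,b>0$ such that, for each $\eta\in(0,1)$, the following hold with probability tending to $1$ as $n\to\infty$:

- $|u_n|\le bn$;
- for every $i_0\le n$, the increments indexed by $J=(i_0,i_0+\eta n]$ have total length at most $b\eta n$;
- each such $J$ has at least $\alpha\eta n$ indices $i$ with $i,i+j_0\in J$ and $u_{i+j_0}=u_ia$.

Let $U$ be the set of all values $u_j$, $j\le n$, in sequences satisfying these conditions. For large $n$, we have $U\subset B_{bn}$ and $\sum_{u\in U}\lambda^{-|u|}\ge n/2$. In the rest of the proof, implied constants are independent of $\eta$ and $n$, and $n$ is large in terms of $\eta$.

*Step 2: a concatenation map.* Call a left coset of $\Gamma$ *heavy* for $v$ if it contains at least $\alpha\eta n$ elements that are $(c,a)$-markers of $v$ of norm at most $(b+2)\eta n$. By Lemma 3, the number of heavy cosets is at most some $K_0$ independent of $v$, $\eta$ and $n$.

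Suppose that $\Gamma$ has infinite index. Fix a finite set of more than $K_0$ elements $t$ with distinct cosets $t^{-1}\Gamma$. For each $v\in B_n$, choose one of them, $t=t(v)$, such that $t^{-1}\Gamma$ is not heavy for $v$. Define
$$\Psi:U\times B_n\to G,\qquad\Psi(u,v)=u*(tv).$$
Thus $\Psi(u,v)=gv$, where $g=uft$ satisfies $d(u,g)=O(1)$ and $g^{-1}\Gamma=t^{-1}\Gamma$.

*Step 3: the fibres are small.* We claim that $\Psi(u,v)=\Psi(u',v')=k$ implies $\|u'\|\le\|u\|+(b+2)\eta n$.

Suppose not. Write $u'=u_j$ in a sequence as in Step 1. Let $i_0\le j$ be the last index with $\|u_{i_0}\|\le\|u\|+\eta n$. By the bound on increments, $J=(i_0,i_0+\eta n]$ ends before $j$, and each $p=u_i$ with $i\in J$ satisfies
$$\|u\|+\eta n<\|p\|\le\|u\|+(b+1)\eta n<\|u'\|-\eta n.$$
Using Lemma 4, we obtain
$$(1|g)_p\ge\|p\|-\|g\|\ge\eta n-O(1),\qquad(k|u')_p\ge(k|u')_1-\|p\|\ge\eta n-O(1).$$

Apply (2), based at $p$, to the sequence $1,g,k,u'$. With (8), this gives $(g|k)_p\le c$. If $pa=u_{i+j_0}$, the sequence $1,g,pa$ similarly gives $(g|pa)_p\le c$. Finally, (2) based at $1$ for the sequence $g,k,u',p$ gives $(g|p)_1\ge\|u\|-O(1)$. Hence
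$$\rho(g,p)\le\|p\|-\|u\|+O(1)\le(b+2)\eta n.$$

So at least $\alpha\eta n$ of the elements $g^{-1}u_i$ are $(c,a)$-markers of $v=g^{-1}k$ of norm at most $(b+2)\eta n$. They lie in $t^{-1}\Gamma$, contradicting the choice of $t$. This proves the claim.

By the claim and Lemma 4(2), each fibre of $\Psi$ has $O(\eta n)$ elements. Also $|\Psi(u,v)|\le|u|+|v|+O(1)=O(n)$. Proposition 5 now yields
$$\frac{n^2}2\le\sum_{(u,v)\in U\times B_n}\lambda^{-|u|-|v|}\le O(\eta n)\sum_{|k|\le O(n)}\lambda^{-|k|}=O(\eta n^2).$$
This is false for small $\eta$. ∎

**Non-amenable quotients.** The argument is of Kesten type; compare [St]. Suppose that $G/H$ is not amenable, and let $\pi$ be the representation of $G$ on $\ell^2(G/H)$. In the series $f_0,\mathbf a,\mathbf M,\mathbf b$, replace the weight of each word $y$ by $t^{|y|}\pi(y)$. The resulting operators are norm-continuous for $0<t<1/\lambda_1$. By (5), the sum $\sum_{g\in H}t^{|g|}$ is the diagonal coefficient at the identity coset of
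$$f_0^\pi(t)+\sum_{k\ge0}\mathbf a^\pi(t)\,\mathbf M^\pi(t)^k\,\mathbf b^\pi(t).$$
It suffices to show that $\mathbf M^\pi(1/\lambda)$ has spectral radius less than $1$. Then some power has norm less than $1$, and by continuity the sum converges for some $t>1/\lambda$.

We check this on each diagonal block. For a non-maximal component it follows by comparison with the scalar block. For a maximal component, the block is conjugate to the operator
$$(Pv)_\sigma=\sum_{y:\sigma\to\sigma'}p(y)\,\pi(y)v_{\sigma'}.$$
Let $\mu$ be the stationary distribution of (7). In the Hilbert norm $(\sum\mu_\sigma\|v_\sigma\|_2^2)^{1/2}$, the operator $P$ has norm at most $1$. If its spectral radius were $1$, there would be $|\zeta|=1$ and a sequence of unit vectors $v$ with $Pv-\zeta v\to0$. Along this sequence,
$$\sum_\sigma\mu_\sigma\sum_{y:\sigma\to\sigma'}p(y)\,\|\pi(y)v_{\sigma'}-\zeta v_\sigma\|_2^2=2-2\,\mathrm{Re}\langle Pv,\zeta v\rangle\to0.$$
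Thus $\|v_\sigma\|_2\to1$ for each $\sigma$, and the functions $|v_\sigma|$ are asymptotically invariant under the label of each closed path at $\sigma$. So the image of $\Gamma$ in $G/H$ is amenable. By Lemma 13 it has finite index, a contradiction.

**Amenable quotients.** Suppose that $G/H$ is amenable. Then $H$ is infinite, hence non-elementary, and we use Lemma 4 with $F\subset H$. Given $n$, choose $N$ such that the symmetric set $E=\{g\in S_n:\|g\|=N\}$ has at least $\lambda^n/(n+1)$ elements.

By Kesten's theorem, $(\#E)^{2k}e^{-o(k)}$ tuples in $E^{2k}$ have product in $H$. Send each such tuple to
$$g_1*(g_2*(\cdots*g_{2k}))\in H\cap B_{2k(n+K)}.$$
This map is at most $K^{2k}$-to-one. The growth rate $\lambda_H$ of $H$ therefore satisfies $\lambda_H^{n+K}\ge\lambda^n/(K(n+1))$. Letting $n\to\infty$ gives $\lambda_H=\lambda$. ∎

## 8. Proof of Theorem D

It suffices to construct a Fuchsian group, since we may embed $\mathbb H^2$ in $\mathbb H^n$.

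For every $R$ there is a compact connected hyperbolic surface $P_R$ with two geodesic boundary components of length $1$, which have disjoint embedded half-collars of width $R$. To see this, take a closed orientable hyperbolic surface with a non-separating simple closed geodesic $c$ of length $1$. By Scott's theorem [Sc], every compact subset of the annular cover associated with $c$ embeds in an intermediate finite cover. Apply this to the $R$-neighbourhood of the core. The resulting lift of $c$ is non-separating, because it maps to a non-zero homology class. Cutting along it gives $P_R$.

We construct compact surfaces $X_1\subset X_2\subset\cdots$, each with one geodesic boundary component of length $1$. Start with a one-holed torus $X_1$ and an interior point $o$.

Given $X_k$, attach a funnel to obtain a complete surface $X_k^*$. Its Fuchsian group is finitely generated and of the second kind, so its limit set has Lebesgue measure zero. Hence almost every ray $\gamma$ from $o$ escapes through the funnel and satisfies $d(o,\gamma(t))/t\to1$. Choose $T_k\ge k$ such that
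$$d(o,\gamma(T_k))\ge(1-1/k)\,T_k\tag{9}$$
holds in $X_k^*$ outside a set of directions of measure at most $2^{-k}$. Obtain $X_{k+1}$ by gluing $P_{T_k+1}$ to $X_k$ along one boundary component.

The union $X_\infty=\mathbb H^2/\Gamma$ is complete, since a path leaving every $X_k$ crosses infinitely many collars. The $T_k$-neighbourhoods of $X_k$ in $X_\infty$ and in $X_k^*$ agree, so (9) holds in $X_\infty$ for the same directions. By the Borel–Cantelli lemma, Lebesgue almost every ray satisfies (9) for all large $k$. Its lift therefore satisfies $\limsup d(\gamma(t),\Gamma o)/t=1$.

It remains to prove divergence. The half-collars of width $1$ just outside the surfaces $X_j$ are disjoint isometric annuli, each separating $o$ from infinity. Consider the function that equals $1$ on $X_1$, decreases linearly by $1/k$ across each of the first $k$ annuli, and is locally constant elsewhere. It has compact support and Dirichlet energy $O(1/k)$. Thus $X_\infty$ has no Green function. Equivalently, $\sum_{g\in\Gamma}e^{-d(o,go)}=\infty$; see [Ni].

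So $\Gamma$ has critical exponent $1$ and is of divergence type. By uniqueness of the conformal density for groups of divergence type [Su, Ni], its Patterson–Sullivan measure is Lebesgue measure. ∎
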